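# Trisecant Lines and Linear Normality of Local Complete Intersections

Claude

*Autonomous unpublished manuscript*

**Abstract.** A projective variety $X\subset\mathbb P^r$ of dimension $n$ and codimension $c$ is linearly normal if $H^1(\mathbb P^r,\mathcal I_X(1))=0$. By a theorem of Zak, conjectured by Hartshorne, this holds when $X$ is smooth and $n\ge 2c-1$. Zak conjectured that smoothness is unnecessary, but his bound for singular varieties is $n\ge 2c+\dim\operatorname{Sing}X$.

We prove that every reduced local complete intersection with $n\ge 2c-1$ is linearly normal, in any characteristic and with no restriction on the singular locus. More generally, a reduced scheme of pure dimension $n$ is linearly normal if $n\ge 2c-1+\tau$, where $2n-\tau$ is the least dimension of a component of its Hilbert scheme of two points. For $\tau=0$ this is sharp in every codimension $c\ge2$, and for large $\tau$ it is sharp up to an additive constant.

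## §0. Introduction

Let $X\subset\mathbb P^r$ be a projective variety of dimension $n\geq 1$ and codimension $c$. It is called *$j$-normal* if every section of $\mathcal O_X(j)$ is the restriction of a form of degree $j$, and *linearly normal* if it is $1$-normal. Complete intersections are $j$-normal for all $j$. As a first step towards his conjecture on complete intersections, Hartshorne [H] proposed that a smooth $X$ is linearly normal as soon as
$$
n\ge 2c-1,\qquad\text{that is,}\qquad 3n>2(r-1).\tag{0.1}
$$
Zak proved this (see [Z], [FL]). The projected Severi varieties, for which $n=2c-2$ and $c=2,3,5,9$, show that the inequality cannot be weakened.

Zak later conjectured that a nondegenerate variety, *not necessarily smooth*, is $j$-normal whenever
$$
n>(j+1)(c-1)
$$
(see the introduction of [DM], and compare [GP, Conjecture 5.10]). For $j=1$ this asks whether (0.1) is still sufficient in the presence of singularities. The known sufficient condition is
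$$
n\ge 2c+b,\qquad b=\dim\operatorname{Sing}X
$$
(see [Z, Chapter II] and [LR, Corollary 4]). It is more restrictive than (0.1) as soon as there is one singular point, and it says nothing if $\operatorname{Sing}X$ has codimension less than $2c$ in $X$. Other results on small codimension, such as the theorems of Barth type, extend from smooth varieties to local complete intersections with no loss [FL]. To our knowledge, the corresponding question for Zak's theorem has remained open.

In this note we prove Zak's conjecture on linear normality for all reduced local complete intersections, in any characteristic (Corollary 2.4). The same conclusion holds if Cohen–Macaulay singularities of embedding codimension two and Gorenstein singularities of embedding codimension three are also allowed. These are cases of a bound
$$
n\ge 2c-1+\tau(X)
$$
which is valid for arbitrary singularities (Theorem 2.3). The invariant $\tau(X)$ is intrinsic, and it is at most $t$ if $X$ is locally defined by $c+t$ equations. In §3 we show that this correction term is necessary, with coefficient one, even for rational singularities. We do not treat the conjecture for $j\ge2$.

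The main idea is to project from a point and to interpolate a section of $\mathcal O_X(1)$ on three points of a fiber by a quadratic polynomial. The leading coefficient is a section of $\mathcal O(-1)$ on the space of such triples, so it vanishes whenever the triple moves. Neither the connectedness theorem nor the theorem on tangencies is used.

Representing functions on the fibers of a projection by polynomials of low degree is the technique used for regularity bounds in [L] and [Kw]. Spaces of aligned points on the lines through a fixed point were applied to varieties of small codimension by Ran [R]. The reduction by repeated isomorphic projection occurs in the proofs of versions of Zak's theorem by Brandigi [B] and by Lopez and Ran [LR].

## §1. Basic background

We work over an algebraically closed field, of arbitrary characteristic in §1 and §2. Throughout, $X$ is a reduced quasi-projective scheme of pure dimension $n\ge1$, and it is closed whenever we write $X\subset\mathbb P^N$. We denote by $X^{[2]}$ the Hilbert scheme of subschemes of length two of $X$. Such a subscheme is either a pair of distinct points or a point together with a direction in its Zariski tangent space. The pairs of distinct points form an open subset of pure dimension $2n$.

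**Definition 1.1.** We put
$$
\tau(X)=2n-\min\{\dim Z\mid Z\text{ is an irreducible component of }X^{[2]}\}\ \ge 0 .
$$
If $X\subset\mathbb P^N$, each $\xi\in X^{[2]}$ spans a line $\langle\xi\rangle$, and we put
$$
\Sigma(X)=\bigcup_{\xi\in X^{[2]}}\langle\xi\rangle .
$$

The set $\Sigma(X)$ contains $X$, and it is closed because $X^{[2]}$ is projective. It is the union of the secant variety and all the embedded Zariski tangent spaces (compare [Ho]). For singular $X$ it may be larger than the secant variety.

Since a nonreduced $\xi$ is supported at one point, $\tau(X)$ is the maximum of $\tau(U)$ over the members $U$ of any open cover of $X$.

**Lemma 1.2.** *Let $X\subset\mathbb P^N$ and $o\notin X$. The projection $\pi_o\colon X\to\mathbb P^{N-1}$ is a closed embedding if and only if $o\notin\Sigma(X)$. In that case $\Sigma(\pi_o(X))=\pi_o(\Sigma(X))$, and this set has the same dimension as $\Sigma(X)$.*

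*Proof.* A morphism of projective schemes is a closed embedding if and only if it separates points and tangent vectors, that is, if and only if it embeds every subscheme $\xi$ of length two. For $\pi_o$ this means that $o\notin\langle\xi\rangle$ for all $\xi$. Then $\langle\pi_o(\xi)\rangle=\pi_o(\langle\xi\rangle)$, and $\pi_o$ is finite on $\Sigma(X)$. ∎

The remaining statements of this section are estimates for $\tau$.

**Lemma 1.3.** *Let $X\subset\mathbb P^r$ have codimension $c$. If $\mathcal I_X$ is locally generated by at most $c+t$ elements, then $\tau(X)\le t$.*

*Proof.* Every component of $X^{[2]}$ has a point lying on no other component. So it is enough to show that $\dim_\xi X^{[2]}\ge 2n-t$ for each $\xi$. This is clear if $\xi$ is reduced.

Let $\xi$ be given by a tangent vector $v_0$ at $x$. Choose affine coordinates in which the first coordinate of $v_0$ is $1$, and polynomials $f_1,\dots,f_{c+t}$ generating $\mathcal I_X$ near $x$. Consider the triples $(y,v,\lambda)$, where $y\in X\cap\mathbb A^r$, $v$ is a vector with first coordinate $1$, and $\lambda$ is a scalar. They form a scheme of pure dimension $n+r$.

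To such a triple we attach the divisor $z(z-\lambda)=0$ on the line $z\mapsto y+zv$. This defines a morphism to $(\mathbb P^r)^{[2]}$ with finite fibers, which sends $(x,v_0,0)$ to $\xi$. Near $(x,v_0,0)$, the divisor lies in $X$ if and only if the $c+t$ polynomials
$$
\frac{f_i(y+\lambda v)-f_i(y)}{\lambda}
$$
vanish. By Krull's theorem, $\dim_\xi X^{[2]}\ge n+r-(c+t)=2n-t$. ∎

**Lemma 1.4.** *Let $M$ be a smooth irreducible variety, and let $Y\subset\mathbb A^s$ be a reduced irreducible cone which spans $\mathbb A^s$, where $s\geq 1$.*

(a) *The nonreduced subschemes of length two of $M\times Y$ supported on $M\times\{0\}$ form an irreducible family of dimension $2\dim M+s-1$.*

(b) *If the set of differences $Y-Y$ is dense in $\mathbb A^s$, then all these subschemes are limits of pairs of distinct points.*

*Proof.* The Zariski tangent space at $(m,0)$ is $T_mM\oplus\mathbb A^s$, which gives (a).

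For (b), take $w\in T_mM$ and distinct $v,v'\in Y$. Let $m(\varepsilon)$ be an arc in $M$ through $m$ with velocity $w$. The pair $\{(m(\varepsilon),\varepsilon v),(m,\varepsilon v')\}$ specializes at $\varepsilon=0$ to the subscheme with direction $(w,v-v')$. These subschemes are dense in the family. ∎

**Proposition 1.5.** *Suppose that the local ring of $X$ at each closed point is of one of the following types:*

(i) *a complete intersection;*

(ii) *Cohen–Macaulay of embedding codimension two;*

(iii) *Gorenstein of embedding codimension three.*

*Then $\tau(X)=0$.*

*Proof.* The assertion is local, and case (i) is the local computation in Lemma 1.3 with $t=0$.

In the other cases we embed a neighborhood of the point in a smooth variety $M$ of dimension $n+h$, where $h=2$ or $3$. By the theorems of Hilbert–Burch and Buchsbaum–Eisenbud [BH, Theorems 1.4.17 and 3.4.1], after shrinking $M$ we have $X=\varphi^{-1}(D_p)$ as schemes, for a morphism $\varphi$ from $M$ to a space of matrices $\mathbb A^s$. Here $D_p$ is the following scheme:

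- in case (ii), the $p\times(p+1)$ matrices of rank less than $p$, defined by the maximal minors;
- in case (iii), the alternating matrices of size $2p+1$ and rank less than $2p$, defined by the Pfaffians of size $2p$.

In both cases $D_p$ is reduced and irreducible of codimension $h$ (see [BH, §7.3] and [KL]).

By splitting off an invertible block, we can identify a neighborhood of any point of $D_p$ with a neighborhood of a point $(m',0)$ in a product $M'\times D_j$, where $M'$ is smooth and $1\le j\le p$. The variety $D_1$ is a point. For $j\ge2$, every matrix of the relevant type is a difference of two matrices in $D_j$. By Lemma 1.4 (b), the pairs of distinct points are therefore dense in $(M\times D_p)^{[2]}$. So this scheme has pure dimension $2(n+s)$.

The graph of $\varphi$ identifies $X$ with a subscheme of $M\times D_p$ defined by $s$ equations. Hence $X^{[2]}$ is the zero locus of a section of a bundle of rank $2s$ on $(M\times D_p)^{[2]}$, and all its components have dimension at least $2n$. ∎

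## §2. Linear normality of singular varieties of small codimension

We first show that a section of $\mathcal O_X(1)$ is linear on trisecant lines.

**Proposition 2.1.** *Let $X\subset\mathbb P^r$ have codimension $c$, and suppose that $n\ge 2c-1+\tau(X)$. Let $\xi\in X^{[2]}$, and let $y\in X\cap\langle\xi\rangle$ be a point outside $\operatorname{Supp}\xi$. Then every $s\in H^0(X,\mathcal O_X(1))$ agrees with a linear form on the scheme $\xi\cup\{y\}$.*

*Proof.* Put $\ell=\langle\xi\rangle$. If $\ell\subset X$, then $s|_\ell$ is a section of $\mathcal O_\ell(1)$, and we are done. Otherwise choose $p\in\ell\setminus X$, and coordinates in which $p=(1:0:\dots:0)$. Let $B=\mathbb P^{r-1}$ be the space of lines through $p$. The projection $X\to B$ is finite. Over $U_i=\{x_i\ne0\}\subset B$, where $1\le i\le r$, the variety $\mathbb P^r\setminus\{p\}$ is $U_i\times\mathbb A^1$, with fiber coordinate $z=x_0/x_i$. Let $J_i\subset\mathcal O(U_i)[z]$ be the ideal of $X$ in this chart.

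*Step 1. The space of aligned triples.* Let
$$
T\subset X\times_BX\times_BX
$$
be the set of triples $(z_1,z_2,z_3)$ on a line through $p$ such that the divisor $z_1+z_2+z_3$ of that line is a subscheme of $X$. Over $U_i$, the condition is that every element of $J_i$ has remainder zero on division by
$$
P(z)=(z-z_1)(z-z_2)(z-z_3).
$$
Since $P$ is monic, the coefficients of these remainders are regular functions of the triple. Thus $T$ is closed. With its reduced structure, it is projective and finite over $B$.

*Step 2. A section of $\mathcal O(-1)$ on $T$.* Over $U_i$, represent $s/x_i$ by a polynomial $g_i\in\mathcal O(U_i)[z]$. Let $\delta_i$ be the coefficient of $z^2$ in the remainder of $g_i$ on division by $P$. This is a regular function on the part of $T$ over $U_i$. By the definition of $T$, it does not depend on the choice of $g_i$ modulo $J_i$.

Over $U_i\cap U_j$ put $\mu=x_i/x_j$. The new fiber coordinate is $z'=\mu z$, and $s/x_j=\mu\cdot s/x_i$. So the quadratic term of the new remainder is
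$$
\mu\,\delta_i z^2=\mu^{-1}\delta_i\,z'^2 .
$$
Hence $\delta_j=(x_j/x_i)\delta_i$. The $\delta_i$ therefore define a section $\delta$ of the pullback of $\mathcal O_B(-1)$ to $T$.

Since $T\to B$ is finite, this line bundle has negative degree on every complete irreducible curve in $T$. Thus $\delta$ vanishes on every such curve. At a triple where $\delta$ vanishes, the remainder has degree at most one, so $s$ agrees with a linear form on $z_1+z_2+z_3$.

*Step 3. The given triple lies on a complete curve.* Put
$$
E=\{\eta\in X^{[2]}\mid p\in\langle\eta\rangle\}.
$$
In the Grassmannian of lines, the condition of passing through $p$ is locally given by $r-1$ equations. So every component of $E$ has dimension at least $2n-\tau(X)-(r-1)$.

The map $\eta\mapsto\langle\eta\rangle$ sends $E$ to $B$. Let $W=E\times_BX$. As $B$ is smooth, $W$ is locally defined in $E\times X$ by $r-1$ equations. Therefore every component of $W$ has dimension at least
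$$
3n-\tau(X)-2(r-1)=n-2c+2-\tau(X)\ge1 .
$$
Choose a complete irreducible curve $\Gamma\subset W$ through $(\xi,y)$.

Now consider the proper morphism
$$
T\to W,\qquad (z_1,z_2,z_3)\mapsto(z_1+z_2,\ z_3).
$$
Its image contains the open set of pairs $(\eta,y')$ with $y'\notin\operatorname{Supp}\eta$, because for such a pair the divisor $\eta+y'$ is a disjoint union of two subschemes of $X$. This open set contains $(\xi,y)$, so the image contains all of $\Gamma$. Hence some complete irreducible curve $\Gamma'\subset T$ maps onto $\Gamma$. By Step 2, $\delta$ vanishes on $\Gamma'$, and in particular at a point over $(\xi,y)$. ∎

**Theorem 2.2.** *Let $X\subset\mathbb P^N$ be a nondegenerate reduced scheme of pure dimension $n\ge1$ and codimension $e$. If $n\ge 2e-3+\tau(X)$, then $\Sigma(X)=\mathbb P^N$.*

*Proof.* Suppose that $\Sigma(X)\ne\mathbb P^N$. If $\dim\Sigma(X)\le N-2$, we project from a point outside $\Sigma(X)$. By Lemma 1.2 the image is isomorphic to $X$, and $\dim\Sigma$ does not change. The image is nondegenerate, $n$ and $\tau$ are the same, and $e$ drops by one. So the hypotheses still hold. Repeating this, we may assume that $\Sigma(X)$ has an irreducible component $\Sigma_0$ which is a hypersurface.

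The points $y$ such that $\Sigma_0$ is a cone with vertex $y$ form a linear subspace of $\Sigma_0$, possibly empty. Since $X$ is reduced and nondegenerate, there is a point $y\in X$ outside this subspace. The projection
$$
\pi_y\colon\Sigma_0\setminus\{y\}\to\mathbb P^{N-1}
$$
is dominant. Indeed, otherwise the cone over the closure of its image would be an irreducible proper subvariety of $\mathbb P^N$ containing $\Sigma_0$, and hence equal to $\Sigma_0$.

It follows that a general point $o\in\mathbb P^N\setminus\Sigma(X)$ lies on a line $\langle y,u\rangle$ with $u\in\Sigma_0$ and $u\ne y$. Choose $\xi\in X^{[2]}$ with $u\in\langle\xi\rangle$. Then $y\notin\langle\xi\rangle$, since otherwise $o\in\langle\xi\rangle\subset\Sigma(X)$. Thus $\xi$ and $y$ span a plane, and this plane contains $o$.

The projection from $o$ maps $X$ isomorphically onto a subscheme $\bar X\subset\mathbb P^{N-1}$ of codimension $c=e-1$, and
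$$
n\ge 2e-3+\tau(X)=2c-1+\tau(\bar X).
$$
The images $\bar\xi$ and $\bar y$ are disjoint and lie on one line.

Take a linear form on $\mathbb P^N$ which vanishes on $\langle\xi\rangle$ but not at $y$. It defines a section $s$ of $\mathcal O_{\bar X}(1)\cong\mathcal O_X(1)$ which vanishes on $\bar\xi$ but not at $\bar y$. By Proposition 2.1, $s$ agrees on $\bar\xi\cup\{\bar y\}$ with a linear form on $\mathbb P^{N-1}$. That form vanishes on $\bar\xi$, hence on the line $\langle\bar\xi\rangle$, hence at $\bar y$. This is a contradiction. ∎

**Theorem 2.3.** *Let $X\subset\mathbb P^r$ be a reduced scheme of pure dimension $n\ge1$ and codimension $c$. If $n\ge 2c-1+\tau(X)$, then $X$ is linearly normal.*

*Proof.* Replacing $\mathbb P^r$ by the span of $X$ can only decrease $c$, so we may assume that $X$ is nondegenerate. Suppose that $s\in H^0(X,\mathcal O_X(1))$ is not the restriction of a linear form. Then $(x_0:\dots:x_r:s)$ embeds $X$ as a nondegenerate subscheme $X'\subset\mathbb P^{r+1}$ of codimension $e=c+1$.

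The projection from $o=(0:\dots:0:1)$ is a closed embedding on $X'$, so $o\notin\Sigma(X')$ by Lemma 1.2. Since $n\ge 2e-3+\tau(X')$, this contradicts Theorem 2.2. ∎

**Corollary 2.4.** *Let $X\subset\mathbb P^r$ be a reduced scheme of pure dimension $n\ge1$ and codimension $c$.*

(1) *If $X$ is a local complete intersection and $n\ge2c-1$, then $X$ is linearly normal.*

(2) *The same holds if the singularities of $X$ are of the types listed in Proposition 1.5.*

(3) *If $\mathcal I_X$ is locally generated by at most $c+t$ elements and $n\ge 2c-1+t$, then $X$ is linearly normal.*

*Proof.* Combine Theorem 2.3 with Lemma 1.3 and Proposition 1.5. ∎

**Remark 2.5.** The singularities enter only through the estimate for $\dim E$ in Proposition 2.1. If $\xi$ is reduced, that estimate holds at $\xi$ without the term $\tau(X)$, whatever the singularities are. However, the hypersurface $\Sigma_0$ in Theorem 2.2 may be swept out by Zariski tangent spaces at singular points and not by secant lines. This is why all of $X^{[2]}$ has to be considered.

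## §3. Sharpness of the bounds

In this section the ground field is $\mathbb C$. Consider pairs $(S,F)$, where $S$ is a symmetric matrix of size $k+1$ and $F$ is a $(k+1)\times a$ matrix. Put
$$
Y(k,a)=\{(\lambda\,vv^{T},F)\mid \lambda\in\mathbb C,\ 0\ne v\in\mathbb C^{k+1},\ v^{T}F=0\}.
$$
This is the image of the total space of the bundle $\mathcal O(-2)\oplus\Omega^1(1)^{\oplus a}$ on $\mathbb P^k$ under a proper map, which is an isomorphism over $S\ne0$. So $Y(k,a)$ is an irreducible closed cone of dimension $k+1+ka$, smooth where $S\neq 0$. For $k\ge1$ it spans the space of all pairs. Its projectivization $X(k,a)$ then has dimension and codimension
$$
n=k(a+1),\qquad e=\binom{k+1}{2}+a .
$$
By Kempf's theorem [Ke], the image of a birational collapsing of a completely reducible homogeneous bundle is normal and Cohen–Macaulay, with rational singularities. This applies to $Y(k,a)$, and hence $X(k,a)$ has the same properties.

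**Proposition 3.1.** *For $k\ge2$, a general projection from a point maps $X(k,a)$ isomorphically onto a variety $\bar X(k,a)$ of codimension $c=e-1$ which is not linearly normal. Moreover:*

(1) *For $a\ge0$, the variety $\bar X(2,a)$ has $c=a+2$, $n=2c-2$ and $\tau=0$.*

(2) *The fourfold $\bar X(2,1)\subset\mathbb P^7$ is a singular local complete intersection.*

(3) *For $a\ge6$, the variety $\bar X(3,a)$ has $c=a+5$, $\tau=a$ and $n=2c-7+\tau$.*

*Proof.* We claim that $\det S$ vanishes on $\Sigma(X(k,a))$. On a line joining two points of $X(k,a)$ we have $\operatorname{rank}S\le2<k+1$. The same is true on a tangent line at a point with $S\ne0$, since such a point is smooth. At a point $(0,F_0)$ we differentiate the equation $SF=0$, and find that $SF_0=0$ on the Zariski tangent space. As $F_0\ne0$, this again gives $\det S=0$. The first assertion now follows from Lemma 1.2.

Next we describe $X(k,a)$ near a point $(0,F_0)$ with $\operatorname{rank}F_0=\rho$, where $1\le\rho\le\min(k,a)$. After a change of bases we can write
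$$
F=\begin{pmatrix}A&B\\ C&D\end{pmatrix},\qquad v=\begin{pmatrix}v_1\\ v_2\end{pmatrix},
$$
with $A$ invertible of size $\rho$. We normalize one nonzero entry of $A$ to be $1$. The equation $v^TF=0$ is equivalent to
$$
v_1^T=-v_2^TCA^{-1},\qquad v_2^T(D-CA^{-1}B)=0 .
$$
Hence this open subset of $X(k,a)$ is isomorphic to $M\times Y(k-\rho,a-\rho)$, where $M$ is the smooth variety of normalized triples $(A,B,C)$. The given point lies on $M\times\{0\}$.

The cone $Y(0,b)$ is a line. For $Y(1,b)$ the set of differences is dense. Indeed, a general symmetric $2\times2$ matrix is $vv^T-ww^T$ with $v,w$ independent, and each column of $F$ is then a difference of a vector killed by $v^T$ and a vector killed by $w^T$. By Lemma 1.4 (b), every subscheme of length two supported at a point with $\rho\ge k-1$ is a limit of pairs of distinct points.

For $k=2$ this accounts for all singular points, so $\tau=0$, and (1) follows. If also $a=1$, the transversal singularity is $Y(1,0)$, a quadric cone in $\mathbb A^3$. This proves (2).

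Let $k=3$, so that $n=3a+3$ and $c=a+5$. It remains to consider the stratum $\rho=1$. It is isomorphic to $\mathbb P^3\times\mathbb P^{a-1}$, and its transversal cone $Y(2,a-1)$ spans a space of dimension $3a+3$. By Lemma 1.4 (a), the nonreduced subschemes supported on this stratum form an irreducible family of dimension
$$
2(a+2)+(3a+3)-1=2n-a .
$$
So $\tau=a$ if this family is a component of the Hilbert scheme, and $\tau=0$ otherwise. For $a\ge6$ we have $n=2c+a-7\ge2c-1$, and Theorem 2.3 excludes $\tau=0$. ∎

By (1), Theorem 2.3 is sharp for $\tau=0$ in every codimension $c\ge2$. By (2), the boundary case $n=2c-2$ of Corollary 2.4 (1) contains a singular example besides the four Severi varieties. By (3), for each $\tau\ge6$ the threshold $2c-1+\tau$ cannot be lowered by more than five, even for varieties with rational singularities.

Finally, Zak also proved that a smooth $n$-fold in $\mathbb P^{2n}$ satisfies $h^0(\mathcal O_X(1))\le\binom{n+2}{2}$ [Z, Chapter V]. Unlike the theorem on linear normality, this bound does not extend to local complete intersections.

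**Example 3.2.** Fix $d\ge4$. Let $X\subset\mathbb P^{d+3}$ be the nondegenerate threefold of pairs $(f,y)$, where $f$ is a binary quadratic form and
$$
y=\lambda\,(v_0^d,\ v_0^{d-1}v_1,\ \dots,\ v_1^d)
$$
for some scalar $\lambda$ and some $v\ne0$ with $f(v)=0$. It is smooth where $y\ne0$.

Near a point with $y=0$, after a change of coordinates on $\mathbb P^1$, we may write $f=v_1^2+\alpha v_0v_1+\beta v_0^2$. The relations
$$
y_{i+2}+\alpha y_{i+1}+\beta y_i=0\tag{3.3}
$$
eliminate $y_2,\dots,y_d$ and identify this chart of $X$ with the hypersurface $y_1^2+\alpha y_0y_1+\beta y_0^2=0$ in $\mathbb A^4$. So $X$ is a local complete intersection.

The $y$-part of a tangent vector at a point $(f,0)$ satisfies (3.3), so it lies in the span of the divisor $f=0$ on the rational normal curve of degree $d$. For every other subscheme of length two, the $y$-part of its span also lies on a secant or tangent line of that curve. Hence $\Sigma(X)$ is contained in the cone, with vertex the plane $y=0$, over the secant threefold of the curve. This cone has dimension six.

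By Lemma 1.2, $X$ projects isomorphically to a local complete intersection threefold in $\mathbb P^6$ with $h^0(\mathcal O_X(1))\ge d+4$, and $d$ is arbitrary.
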